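\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbb{F}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Rot}{Rot}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}[subsection]
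\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[The classification of cyclic blocks]
{The classification of blocks with cyclic defect groups up to source algebra equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $p$-block with cyclic defect group is determined up to source algebra
equivalence by its Brauer tree, a type function on this tree, and an
endo-permutation module. We determine which of these triples occur.

For every odd $p$ we prove that the last two invariants can be prescribed freely.
Thus each Morita equivalence class of blocks with cyclic defect group of order
$p^l$ consists of exactly $2^l$ source algebra equivalence classes. For $p\geq7$
we determine the Brauer trees of all finite groups, apart from finitely many that
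come from sporadic groups and exceptional covering groups. For $p>71$ this
classifies the cyclic $p$-blocks up to Morita equivalence and up to source
algebra equivalence.
\end{abstract}

\maketitle

\section{Introduction}

Throughout this article, blocks are blocks of finite group algebras over an
algebraically closed field $k$ of odd characteristic $p$. Those with a
non-trivial cyclic defect group are called \emph{cyclic}.

The conjectures of Donovan and Puig assert that a given defect group admits only
finitely many blocks up to Morita equivalence, respectively source algebra
equivalence. A proof of the former has recently been announced \cite{OAI}.
Finiteness does not tell us which classes occur. This question has remained open,
for both notions of equivalence, even for cyclic blocks, where the two
conjectures have long been known; see the introduction of \cite{HL2}.

Let $\bB$ be a block with cyclic defect group $D$ of order $p^l$. Its Morita
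equivalence class is given by its planar embedded Brauer tree. Linckelmann
\cite{Li96} proved that its source algebra is given by the tree, an alternating
type function on the vertices, and an endo-permutation $kD$-module $W(\bB)$. There
are two type functions, and $2^{l-1}$ candidates for $W(\bB)$. All candidates occur
in $p$-solvable groups, by constructions of Dade \cite{Da66} and Mazza \cite{Ma03},
but there the tree is always a star. Hiss and Lassueur \cite{HL1} asked which
triples occur in general, and which modules $W(\bB)$ can accompany the other trees.
In \cite{HL1,HL2,HL3} they investigate quasisimple groups, where $W(\bB)$ turns out
to be severely restricted.

As for the trees, Feit \cite{Fe84} showed that up to unfolding they all come from
quasisimple groups. Fong and Srinivasan \cite{FS90} treated the classical groups,
and Craven, Dudas and Rouquier \cite{CDR} completed the determination of the trees
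of unipotent blocks. The latter authors point to the isolated blocks as the
remaining obstacle for $p>71$, and report that these are being studied by Craven
and Kessar. To obtain a classification, one also has to decide which unfoldings
occur.

Let us describe our results. Section~2 contains the preliminaries. In Section~3 we
prove that \emph{if a Brauer tree occurs, then it occurs with either type function
and with every candidate for $W(\bB)$}; see Theorem~\ref{MainSigns}. So the
restrictions found for quasisimple groups disappear for arbitrary finite groups.
The required blocks live in extensions of the original group by solvable
$p'$-groups. We build these from a single example, of the kind used by Dade and
Mazza, by tensor induction from subgroups chosen to have odd index in the
normalizers of the cyclic $p$-subgroups. The construction works for arbitrary
defect groups; see Corollary~\ref{ArbitraryDefect}.

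Section~4 deals with the isolated blocks of $E_8(q)$ that are not accessible to
reality arguments. In one case we need to know that a summand of the cohomology of
a $28$-dimensional Deligne--Lusztig variety is concentrated in the middle degree.
We prove this with the methods of Bonnaf\'e and Rouquier \cite{BR03,BR08}.

In Section~5, which uses the classification of the finite simple groups, we
determine the trees; see Theorem~\ref{MainTrees}. For $p>71$, \emph{a Brauer tree
with $e$ edges and multiplicity $(p^l-1)/e$, where $e\mid p-1$, occurs if and only
if it is one of the following}:
\begin{itemize}
\item an unfolding of a line, with the exceptional vertex in any position;
\item an unfolding of one of the finitely many known trees of unipotent
$\Phi_d$-blocks of the groups of type $G_2$, $F_4$, $E_6$, ${}^2E_6$, $E_7$, $E_8$,
with $d\mid p-1$;
\item an unfolding of a unipotent tree of a Suzuki or Ree group, subject to an
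explicit condition on the order of $2$ or $3$ modulo $p$.
\end{itemize}
Together with Theorem~\ref{MainSigns}, this classifies the cyclic $p$-blocks up to
source algebra equivalence for $p>71$; see Corollary~\ref{Classification}. The
classification is also complete for $p=3$. For $7\leq p\leq71$ finitely many trees
have to be added. These are not all known, as some trees of the two largest
sporadic groups are undetermined; see \cite{CDR}. For $p=5$ we do not decide which
trees with four edges occur.

\section{Preliminaries}

We let $(K,\cO,k)$ be a $p$-modular system that is large enough for the groups at
hand. The letter $D$ denotes a cyclic group of order $p^l>1$, and
$D_j=\langle u_j\rangle$ its subgroup of order $p^j$.

\subsection{Brauer trees and their unfoldings}

\begin{defn}
A \emph{Brauer tree for $D$} is a planar embedded tree $\tau$ whose number of edges
$e=e(\tau)$ divides $p-1$, together with an \emph{exceptional vertex} if
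$m:=(p^l-1)/e>1$. We put $m_v:=m$ if $v$ is exceptional, and $m_v:=1$ for all other
vertices.

If $fe\mid p-1$, the \emph{unfolding} $\wedge^f\tau$ is obtained from $f$ copies of
$\tau$ by identifying their exceptional vertices, the cyclic ordering at this
vertex being repeated $f$ times. The new vertex is exceptional unless $m=f$. Also
$\wedge^1\tau:=\tau$.
\end{defn}

Let $\Rot(\tau)$ be the group of automorphisms of $\tau$ preserving the cyclic
orderings, the bipartition and the exceptional vertex. It commutes with the walk
around $\tau$, so it is cyclic and acts freely on the edges. Hence it fixes a
vertex and acts freely on the remaining ones. For $A\leq\Rot(\tau)$, the quotient
$\tau/A$ is a Brauer tree for $D$; if $A\neq1$, its exceptional vertex is the image
of the fixed vertex. We have $\tau=\wedge^{|A|}(\tau/A)$. The tree
$\tau^\flat:=\tau/\Rot(\tau)$ is unchanged if $\tau$ is unfolded.

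A \emph{line} is a tree without vertices of valency greater than~$2$. We call
$\tau$ \emph{linear} if it is an unfolding of a line; equivalently, if
$\tau^\flat$ is a line.

\subsection{The invariants of a cyclic block}\label{Invariants}

Let $\bB$ be a block of $G$ with defect group $D$, Brauer tree $\tau(\bB)$ and
$e(\bB)$ simple modules. Two cyclic blocks are Morita equivalent if and only if
their Brauer trees, with multiplicities, are isomorphic. We say that a Brauer tree
\emph{occurs} if it is of the form $\tau(\bB)$.

Let $\chi\in\Irr(\bB)$ be non-exceptional. By \cite[Lemma~3.2, Theorem~3.4]{HL1},
the $\chi(u_j)$ are non-zero integers. The sign of $\chi(u_1)$ is the \emph{type}
of $\chi$; types alternate along the tree. The signs of $\chi(u_1)\chi(u_j)$ for
$2\leq j\leq l$ determine $W(\bB)$, through a bijection between $\{\pm1\}^{l-1}$ and
the indecomposable capped endo-permutation $kD$-modules on which $D_1$ acts
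trivially. By \cite[Theorem~2.7]{Li96}, two blocks with defect group $D$ are source
algebra equivalent if and only if they have the same module $W$ and there is an
isomorphism of their Brauer trees preserving types.

We also need Green's walk \cite{Gr74}. Let $\cH^+(\bB)$ be the set of Green
correspondents of the simple modules of the Brauer correspondent of $\bB$ in
$N_G(D_1)$. The elements of $\cH(\bB):=\cH^+(\bB)\cup\Omega\cH^+(\bB)$ are the
\emph{hooks}. They correspond to the pairs consisting of a simple module $S$ and an
end $v$ of its edge; the hook is uniserial, with top $S$ and length $m_v\val(v)$.
The Heller operator $\Omega$ permutes the $2e(\bB)$ hooks cyclically. Let $\nu$
exchange the two hooks with the same top. Then the edges of $\tau(\bB)$ are the
orbits of $\nu$, and the vertices, with their cyclic orderings, are the cycles of
$\Omega\nu$.

\subsection{Preliminaries from representation theory}

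The first lemma is a version of \cite[Lemma~4.3]{Fe84} for embedded trees.

\begin{lem}\label{Normal}
Let $N\unlhd G$, and let $\bB$ be a block of $G$ with defect group $D\leq N$
covering the block $\bb$ of $N$. The stabilizer of $\bb$ in $G$ acts on $\tau(\bb)$
through a subgroup $A\leq\Rot(\tau(\bb))$, and $\tau(\bB)$ is an unfolding of
$\tau(\bb)/A$. In particular, $\tau(\bB)^\flat=\tau(\bb)^\flat$.
\end{lem}

\begin{proof}
By the Fong--Reynolds theorem we may assume that $\bb$ is $G$-stable. Then $D$ is a
defect group of $\bb$, and $G=NH$ with $H:=N_G(D_1)$. So $G$ preserves
$\cH^+(\bb)$, which gives the first claim.

Every $\bB$-module is relatively $N$-projective. Hence a non-projective
indecomposable $\bB$-module $M$ restricts to a direct sum of $G$-conjugates of a
non-projective indecomposable $\bb$-module $M_1$. Also, a $\bB$-module is
semisimple if and only if its restriction is, so $M$ and $M_1$ have the same Loewy
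length. The Green correspondent $M'$ of $M$ is the only indecomposable summand of
$M_H$ whose vertices contain $D_1$. Thus the Green correspondent of $M_1$ is a
summand of $M'_{H\cap N}$, and it is simple if $M'$ is.

Therefore $M\mapsto M_1$ defines a map $\cH(\bB)\to\cH(\bb)/A$ which preserves
lengths and commutes with $\Omega$ and $\nu$. Put $\tau':=\tau(\bb)/A$. As $\Omega$
is transitive, all fibres have the same size $f$, and we get a map of planar trees
$\tau(\bB)\to\tau'$ of degree $f$. If $v$ lies over $v'$, then $\val(v')$ divides
$\val(v)$, and $m_v\val(v)=m_{v'}\val(v')$. So a non-exceptional vertex of $\tau'$
has $f$ preimages, all non-exceptional and of the same valency. Now $\tau(\bB)$ has
$fe(\tau')+1$ vertices. Hence $f=1$ if $\tau'$ has no exceptional vertex, and
otherwise the exceptional vertex has a single preimage. Away from this vertex, the
map is an unramified covering of a forest, and so is trivial. Thus
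$\tau(\bB)=\wedge^f\tau'$.
\end{proof}

Suppose, in this situation, that $\bb$ is $G$-stable. Choose a maximal $\bb$-Brauer
pair $(D,\bb_D)$, and let $\cI_G(\bb)\leq\FF_p^\times$ be the group of automorphisms
of $D_1$ induced by $U:=N_G(D,\bb_D)$. Then $|\cI_N(\bb)|=e(\bb)$. By the Frattini
argument $G=NU$, so $\cI_G(\bb)/\cI_N(\bb)$ is a quotient of $G/NC_G(N)$.

\begin{lem}\label{Inertial}
{\rm(a)} The number $e(\bB)$ divides $|\cI_G(\bb)|$.

{\rm(b)} If $G/N$ is a cyclic $p'$-group and $G$ fixes the simple $\bb$-modules,
then $\tau(\bB)=\wedge^f\tau(\bb)$ with $f=[\cI_G(\bb):\cI_N(\bb)]$.
\end{lem}

\begin{proof}
(a) There is a maximal $\bB$-Brauer pair $(D,\bB_D)$ such that $\bB_D$ covers
$\bb_D$. As $C_G(D)$ is transitive on the blocks covered by $\bB_D$, we have
$N_G(D,\bB_D)\leq C_G(D)U$.

(b) Put $n:=[G:N]$. The blocks covering $\bb$ have defect group $D$, and together
they have $n\,e(\bb)$ simple modules. They give rise to distinct blocks $\bB_D$, so
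their number is at most $[C_U(D):C_N(D)]=n/f$. By (a), each of them has at most
$f e(\bb)$ simple modules. Hence $e(\bB)=fe(\bb)$, and Lemma~\ref{Normal} applies.
\end{proof}

The next lemma is the classical argument on the real stem; compare \cite{Fe84}.

\begin{lem}\label{Reality}
Let $\bb$ be a cyclic block of $N\unlhd\tilde N$, and let $\iota\in\Aut(N)$.
Suppose that all vertices of $\tau(\bb)$, with at most one exception, carry a
character $\chi$ such that $\overline{\chi\circ\iota}$ is $\tilde N$-conjugate to
$\chi$. Then $\tau(\bb)$ is linear.
\end{lem}

\begin{proof}
After composing $\iota$ with conjugation by an element of $\tilde N$, the
anti-automorphism $g\mapsto\iota(g)^{-1}$ stabilizes $\bb$. It then induces an
automorphism of $\tau(\bb)$ reversing all cyclic orderings. Let $A$ be the group of
rotations induced by the stabilizer of $\bb$ in $\tilde N$. The induced
automorphism of $\tau(\bb)/A$ fixes all vertices but at most one, hence all
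vertices and all edges. So every valency in $\tau(\bb)/A$ is at most~$2$.
\end{proof}

\subsection{Preliminaries on finite reductive groups}\label{Reductive}

Let $\bG$ be a connected reductive group in characteristic $r\neq p$, with
Steinberg morphism $F$ and dual group $\bG^*$. We write $G:=\bG^F$, and likewise
for $F$-stable subgroups. Our general reference is \cite{GM}. For a semisimple
$p'$-element $s\in G^*$, let $e_s^G$ be the sum of the block idempotents meeting the
Lusztig series $\cE(G,s)$; see \cite{BM89}. For a block $\bb$ of $kGe_s^G$, or a sum
of such blocks, put $\cE(\bb):=\Irr(\bb)\cap\cE(G,s)$.

If $p$ is good and does not divide $|Z(\bG)/Z^\circ(\bG)|$, then $\cE(\bb)$ is a
basic set for $\bb$ \cite{Ge93}. If, moreover, $\bb$ is cyclic, then $\cE(\bb)$
labels all vertices of $\tau(\bb)$ but one. Automorphisms of $G$ stabilizing $\bb$
preserve $\cE(\bb)$ and so fix the remaining vertex. Hence
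\begin{equation}\label{Free}
\text{the group of rotations they induce acts freely on }\cE(\bb).
\end{equation}

If $\bL^*=C_{\bG^*}(s)$ is a Levi subgroup, then $s$ defines a linear character
$\hat s$ of the dual Levi subgroup $L$, and $kLe_s^L$ is the twist by $\hat s$ of
the sum of the unipotent blocks. By the Bonnaf\'e--Rouquier theorem
\cite[\S11]{BR03}, a bimodule affording $\pm R_L^G$ induces a Morita equivalence
between $\cO Le_s^L$ and $\cO Ge_s^G$.

Suppose that $Z(\bG)$ is connected. We write $J$ for the Jordan decomposition of
Digne and Michel \cite{DM90}, extended to a linear isometry from the unipotent
class functions on $C_{G^*}(s)$ to the span of $\cE(G,s)$. It sends
Deligne--Lusztig characters to the corresponding Deligne--Lusztig characters, up to
one global sign. It is compatible with multiplication by linear characters, with
the bijection $\pm R_L^G$ above, and with automorphisms \cite[Theorem~3.1]{CS13}.

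Call $\chi\in\Irr(G)$ \emph{plain} if no other irreducible character has the same
uniform projection. Let us count ${}^3D_4$, but not ${}^2B_2$, among the classical
types. If all simple factors of $C_{\bG^*}(s)$ are of classical type, then all
characters in $\cE(G,s)$ are plain; see \cite[\S6]{DM90} and
\cite[\S\S4.4, 4.5]{GM}. This holds for every semisimple $s$.

\begin{lem}\label{Plain}
Let $\bG$ be simple and simply connected, with regular embedding
$\bG\to\tilde\bG$. Let $\bb$ be a cyclic block of a central quotient of $G$. If all
vertices of $\tau(\bb)$ but at most one carry a character lying under a plain
character of $\tilde G$, then $\tau(\bb)$ is linear.
\end{lem}

\begin{proof}
Let $\iota$ be an automorphism of $\tilde\bG$ commuting with $F$ and acting as
$-w_0$ on the based root datum. It inverts the centre, and it sends each pair
$(\tilde\bT,\theta)$ to a $\tilde G$-conjugate of $(\tilde\bT,\theta^{-1})$. So
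$\chi\mapsto\overline{\chi\circ\iota}$ fixes all Deligne--Lusztig characters of
$\tilde G$, hence all plain characters. Apply Lemma~\ref{Reality}.
\end{proof}

\begin{lem}\label{Factor}
Let $p\geq7$, and suppose that $[\bL,\bL]$ is the direct product of $F$-stable
simple groups of types $E_6$, $E_7$, $B_2$ or $A_1$. Let $\bc$ be a cyclic unipotent
block of $L$ with $e(\bc)>1$. Then $\tau(\bc)$ is the tree of a unipotent block
$\bc_0$ of one of these factors, and restriction induces a bijection
$\cE(\bc)\to\cE(\bc_0)$, up to multiplicities.
\end{lem}

\begin{proof}
Put $L':=[\bL,\bL]^F$. As $e(\bc)>1$, the prime $p$ does not divide
$|Z^\circ(\bL)^F|=[L:L']$. Restriction to $L'$ is a bijection on unipotent
characters. Hence $\bc$ covers a unipotent block $\bc'$ whose simple modules are
fixed by $L$, and $e(\bc)\leq e(\bc')$. By Lemma~\ref{Normal},
$\tau(\bc)=\tau(\bc')$. Finally, $\bc'$ is a tensor product of blocks of the
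factors, all but one of them of defect zero.
\end{proof}

\section{The type function and the module $W(\bB)$}

In this section $G$ is an arbitrary finite group.

\subsection{Twists}

\begin{defn}
A \emph{sign function} on $G$ is a map $\varepsilon$ from the conjugacy classes of
cyclic $p$-subgroups of $G$ to $\{\pm1\}$ with $\varepsilon(1)=1$. A \emph{twist} of
$G$ is a pair $(\hat G,\rho)$, where $\hat G$ is an extension of $G$ by a solvable
normal $p'$-subgroup $N$, and $\rho$ is a $p$-rational character of $\hat G$ whose
restriction to $N$ is irreducible.
\end{defn}

Let $(\hat G,\rho)$ be a twist, and lift a generator of a cyclic $p$-subgroup
$C\leq G$ to a $p$-element $\hat u\in\hat G$. Then $\rho(\hat u)$ is a rational
integer depending only on the class of $C$. It is congruent to $\rho(1)$ modulo
$p$, hence non-zero. Its sign defines a sign function on $G$. We call the sign
functions arising in this way \emph{realizable}.

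\begin{lem}\label{Closure}
{\rm(a)} A product of realizable sign functions is realizable.

{\rm(b)} The pullback of a realizable sign function along a group homomorphism is
realizable.

{\rm(c)} If $\varepsilon$ is realizable on $H\leq G$, then so is the sign function
\[
\varepsilon^G(C):=\prod_{CgH\in C\backslash G/H}\varepsilon(C^g\cap H)
\]
on $G$.
\end{lem}

\begin{proof}
For (a) and (b), take fibre products. For (c), let $(\hat H,\rho)$ realize
$\varepsilon$, with kernel $N$, and put $n:=[G:H]$. A transversal defines an
embedding of $G$ into $H\wr S_n$. Let $\hat G$ be the preimage of $G$ in
$\hat H\wr S_n$; it is an extension of $G$ by $N^n$. If $V$ affords $\rho$, the
wreath product acts on $V^{\otimes n}$, and $N^n$ acts irreducibly. The character
value of an element is the product of the values of $\rho$ on its cycle products.
So this character is $p$-rational. Let $\hat u$ be a $p$-element lifting a generator
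of $C$. Its cycles correspond to the double cosets $CgH$, and the cycle product is a
$p$-element lifting a generator of an $H$-conjugate of $C^g\cap H$. This gives the
formula.
\end{proof}

\subsection{Prescribing signs}

\begin{lem}\label{Base}
The sign function on $\FF_p\rtimes\FF_p^\times$ with value $-1$ on $\FF_p$ is
realizable.
\end{lem}

\begin{proof}
Choose a prime $r>p$ which is a primitive root modulo $p$. Put $h:=(p-1)/2$ and
$M:=\FF_{r^{2h}}$, and write $\bar x:=x^{r^h}$. Choose $a\neq0$ in $M$ with
$\bar a=-a$. Then $\langle x,y\rangle:=\Tr_{M/\FF_r}(ax\bar y)$ is a non-degenerate
alternating form. As $a^{r-1}\in\FF_{r^h}$, there is $c\in M$ with
$c\bar c=a^{r-1}$. The map $\phi:x\mapsto cx^r$ preserves the form. So does
multiplication by a primitive $p$th root of unity $\zeta$, because
$\bar\zeta=\zeta^{-1}$. We have $\phi\zeta\phi^{-1}=\zeta^r$, and $\phi^{2h}$ is
multiplication by
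\[
(c\bar c)^{(r^h-1)/(r-1)}=a^{r^h-1}=-1.
\]
Hence $Q:=\langle\zeta,\phi\rangle$ has order $2p(p-1)$, and
$Q/\langle-1\rangle\cong\FF_p\rtimes\FF_p^\times$.

The group $Q$ acts on the extraspecial group $R:=M\times\FF_r$ with multiplication
$(x,\alpha)(y,\beta)=(x+y,\alpha+\beta+\langle x,y\rangle)$. A faithful irreducible
character $\theta$ of $R$ has degree $r^h$ and is $Q$-invariant. As
$r\nmid|Q|$, it has a unique extension $\rho$ to $R\rtimes Q$ whose determinant is
trivial on $Q$; see \cite[Corollary~8.16]{Is76}. By uniqueness, $\rho$ is
$p$-rational. So $(R\rtimes Q,\rho)$ is a twist, with kernel
$R\rtimes\langle-1\rangle$.

If $V$ affords $\rho$, the images of the elements $(x,0)$ form a basis of $\End(V)$
permuted by $Q$. As $\zeta$ fixes only $0\in M$, we get $\rho(\zeta)^2=1$. Finally
$\rho(\zeta)\equiv r^h\equiv-1\pmod p$, so $\rho(\zeta)=-1$.
\end{proof}

\begin{prop}\label{AllSigns}
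Every sign function on $G$ is realizable.
\end{prop}

\begin{proof}
Let $C\leq G$ be a non-trivial cyclic $p$-subgroup. Put $H:=C\rtimes R$, where $R$
is a Sylow $2$-subgroup of $N_G(C)$. The action of $R$ on $C/C^p$ gives a
homomorphism $H\to\FF_p\rtimes\FF_p^\times$. By Lemmas~\ref{Base} and
\ref{Closure}(b), the sign function on $H$ which is $-1$ on $C$ and $1$ on the
proper subgroups of $C$ is realizable. Let $\varepsilon_C$ be the sign function on
$G$ obtained from it by Lemma~\ref{Closure}(c).

Then $\varepsilon_C(C')=1$ unless $C'$ contains a conjugate of $C$. Moreover,
$C^g\cap H=C$ if and only if $g\in N_G(C)$, and in this case $CgH=gH$. Hence
\[
\varepsilon_C(C)=(-1)^{[N_G(C):H]}=-1.
\]
By triangularity, the $\varepsilon_C$ generate the group of all sign functions.
Apply Lemma~\ref{Closure}(a).
\end{proof}

\subsection{The source algebra equivalence classes}

Let $(\hat G,\rho)$ be a twist of $G$ with kernel $N$, and let $V$ be a lattice
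affording $\rho$. If $e_\rho$ is the central idempotent of $\rho_N$, then
$\cO\hat Ge_\rho\cong\End_\cO(V)\otimes\cO G$ as interior $\hat G$-algebras. So each
block $\bB$ of $G$ gives a Morita equivalent block $\hat\bB$ of $\hat G$, with
$\Irr(\hat\bB)=\{\rho\chi\mid\chi\in\Irr(\bB)\}$. A defect group of $\hat\bB$ maps
isomorphically onto one of $\bB$. This is Fong's second reduction; see
\cite[Theorem~6.8.13]{Li18}.

\begin{thm}\label{MainSigns}
Let $p$ be odd and let $\bB$ be a block of $G$ with defect group $D$. Choose one of
the two alternating sign distributions on $\tau(\bB)$, and an indecomposable capped
endo-permutation $kD$-module $W$ on which $D_1$ acts trivially. Then some extension
of $G$ by a solvable $p'$-group has a block $\hat\bB$ with Brauer tree $\tau(\bB)$,
with the chosen type function, and with $W(\hat\bB)\cong W$.

In particular, the blocks Morita equivalent to $\bB$ fall into exactly $2^l$ source
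algebra equivalence classes.
\end{thm}

\begin{proof}
Let $\chi\in\Irr(\bB)$ be non-exceptional, and take any twist. Then $\rho\chi$ is
non-exceptional in $\hat\bB$. If $e(\bB)>1$, this is seen from the decomposition
matrix. If $e(\bB)=1$, the non-exceptional character is the only $p$-rational one
\cite[Subsection~2.3]{HL2}, and $\rho$ is $p$-rational.

The groups $D_1,\ldots,D_l$ have distinct orders, so they are not conjugate in $G$.
By Proposition~\ref{AllSigns}, we can choose the twist so that the $l$ numbers
$\rho(\hat u_j)\chi(u_j)$ have any prescribed signs. The first claim now follows
from Subsection~\ref{Invariants}.

It remains to see that no automorphism of the Brauer tree exchanges the two type
functions. Such an automorphism fixes no vertex, so it flips an edge, and $e(\bB)$
is odd. Also there is no exceptional vertex, so $e(\bB)=p-1$ is even, a
contradiction.
\end{proof}

For odd $p$, the following extends Mazza's theorem \cite{Ma03} on $p$-nilpotent
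groups to all blocks.

\begin{cor}\label{ArbitraryDefect}
Let $\bB$ be a block of $G$ with an arbitrary defect group $P$, and let $v$ be a
$G$-stable torsion element of the Dade group of $P$ over $k$. Then there is a twist
such that the Morita equivalence between $\bB$ and $\hat\bB$ has a source of
class~$v$.
\end{cor}

\begin{proof}
By \cite[Lemma~3.2]{HL1}, the restrictions of $v$ to the cyclic subgroups of $P$
are encoded by a sign function on $P$. As $v$ is $G$-stable, this extends to a sign
function on $G$. Realize it as in Proposition~\ref{AllSigns}. The source of the
equivalence is the cap of $V_P$, and its class $v'$ agrees with $v$ on all cyclic
subgroups. By the Mackey formula, $v'$ arises from the Dade group of a group of
order $p$ by restrictions, inflations, tensor inductions and sums, so it is
torsion. For odd $p$, torsion elements are detected on cyclic subgroups
\cite{BT00,CT05}. Hence $v'=v$.
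\end{proof}

\section{Isolated blocks of $E_8(q)$}

In this section $p\geq7$ and $G=E_8(q)$, and $d$ is the order of $q$ modulo $p$. We
let $s\in G^*$ be a semisimple element with $\bH:=C_{\bG^*}(s)=\bE\bC$, where
$(\bE,\bC)$ is of type $(E_7,A_1)$ or $(E_6,A_2)$. So $s$ has order $2$ or $3$. In
the second case, both factors are split if $q\equiv1\pmod3$, and both are twisted
otherwise. For unipotent characters $\lambda$ of $E$ and $\mu$ of $C$ put
$\chi_{\lambda,\mu}:=J(\lambda\otimes\mu)$. Every $\mu$ is uniform, and so is
$\xi:=\sum_\lambda\lambda(1)\lambda$.

\subsection{The blocks}

\begin{lem}\label{E8Blocks}
{\rm(a)} If $d\in\{1,2,3,4,6\}$, every cyclic block of $kGe_s^G$ has a linear
Brauer tree.

{\rm(b)} Otherwise, there is for every $\mu$ a sum $\bb_\mu$ of blocks of $kGe_s^G$
such that $\cE(\bb_\mu)$ consists of the $\chi_{\lambda,\mu}$, with $\lambda$
arbitrary.
\end{lem}

\begin{proof}
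We use the results of \cite[\S\S3, 4]{CE99}. A block $\bb$ of $kGe_s^G$ is labelled
by a $d$-cuspidal pair $(\bM,\zeta)$ with $\zeta\in\cE(M,s)$. The connected centres
of $\bM^*$ and $C_{\bM^*}(s)$ have the same Sylow $\Phi_d$-torus $\bZ$. If
$\bM=\bG$, then $\cE(\bb)=\{\zeta\}$, and there is nothing to prove for $\bb$. If
$\bM$ is a maximal proper $d$-split Levi subgroup, $\cE(\bb)$ is the set of
constituents of $R_M^G(\zeta)$. The group $Z(\bM)^F_p$ has centralizer $\bM$ and
lies in a defect group. If $d>2$ and the defect group is abelian, the two are
equal.

(a) As $\bb$ is cyclic, $\bZ$ has order polynomial $\Phi_d$. If $d\leq2$, then
$N_G(D)$ normalizes $\bM$, hence the one-dimensional $\Phi_d$-torus of $Z(\bM)$.
This torus contains $D_1$, so $e(\bb)\leq2$.

Let $d\in\{3,4,6\}$, so that $|D|=\Phi_d(q)_p$. The following table lists the
unipotent characters $\lambda$ that are not plain, with the multiplicities of
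$\Phi_3$, $\Phi_4$, $\Phi_6$ in $|E|/\lambda(1)$; see \cite[\S4.5]{GM} and
\cite[\S13.9]{Ca85}.
\[
\begin{array}{llc}\hline
E&\lambda&\Phi_3,\Phi_4,\Phi_6\\ \hline
E_6(q)&E_6[\theta^{\pm1}]&3,0,2\\
{}^2E_6(q)&{}^2E_6[\theta^{\pm1}]&2,0,3\\
E_7(q)&\text{the series of }E_6[\theta^{\pm1}]&3,0,3\\
E_7(q)&E_7[\pm i]&0,0,3\\
E_7(q)&\phi_{512,11},\ \phi_{512,12}&3,0,0\\ \hline
\end{array}
\]
The polynomial $\Phi_d$ divides $|C|$ only if $\bC$ has type $A_2$ and $d\neq4$. So
for these $\lambda$, the $p$-part of $|G|/\chi_{\lambda,\mu}(1)$ is never $|D|$. As
all characters of a cyclic block have height zero, $\cE(\bb)$ consists of plain
characters. Apply Lemma~\ref{Plain}.

(b) Now $\Phi_d$ has degree at least $4$. It does not divide $|C|$, and it divides
$|E|$ at most once. So $\bM$ is maximal, and $C_{\bM^*}(s)=\bE_1\bC$, where
$\bE_1:=C_\bE(\bZ)$ has semisimple rank at most $3$ and is therefore of type $A$.
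Thus $\zeta$ is uniform. If it corresponds to $\lambda_1\otimes\mu$, then
$R_M^G(\zeta)=\pm J(R_{E_1}^E(\lambda_1)\otimes\mu)$. Hence $\mu$ is constant on
$\cE(\bb)$.
\end{proof}

For the rest of this section, assume that $d\notin\{1,2,3,4,6\}$. Then
$p\nmid|C|$.

\subsection{The crucial case}

Suppose that $\bC$ is of type ${}^2A_2$, so that $q\equiv-1\pmod 3$, and let
$\gamma$ be the cuspidal unipotent character of $C$. Let $\bL$ be a Levi subgroup
of $\bG$ dual to $\bE\bS$, where $\bS\leq\bC$ is a torus with $|S|=q^2-q+1$.

\begin{prop}\label{Middle}
There is a parabolic subgroup with Levi complement $\bL$ whose Deligne--Lusztig
variety $Y$ satisfies $\bb_\gamma H_c^i(Y,k)e_s^L=0$ for all $i\neq28$.
\end{prop}

\begin{proof}
Number the simple roots as in Bourbaki. Let $I:=\{1,\ldots,6\}$ and
$I':=\{1,\ldots,7\}$, of types $E_6$ and $E_7$. With $w_I$, $w_{I'}$, $w_0$ denoting
longest elements, put
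\[
x:=w_Iw_{I'},\qquad t:=s_8,\qquad w:=xt.
\]
The elements $x$ and $t$ generate the stabilizer of $I$ in the Weyl group, which is
of type $G_2$ \cite{Ho80}. We have $\ell(x)=27$ and $\ell(w)=28$, and
$w^3=w_Iw_0$ has length $84$.

Let $\bT$ be a split maximal torus. Up to conjugacy in $\bG^*$, the element $s$
lies in $\bT^*$, and each root takes on $s$ the value $\omega^c$, where $\omega$ is a
fixed primitive cube root of unity and $c$ is the coefficient of $\alpha_7$. Then
$t(s)=s$ and $x(s)=s^{-1}=F(s)$. We may identify $L$ with $\bL_I^{\dot wF}$. Let
$\bV$ be the unipotent radical of the standard parabolic subgroup $\bP_I$, and put
\[
Y:=\{g\bV\mid g^{-1}F(g)\in\bV\dot w\bV\},\qquad X:=Y/L.
\]
These varieties are smooth of dimension $28$. The points of $X$ are the conjugates
$\bP$ of $\bP_I$ such that $(\bP,F(\bP))$ is in relative position $w$.

\emph{Step 1. The variety $Y$ is affine.} We argue as in \cite{BR08}. The map
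$\bP\mapsto(\bP,F(\bP),F^2(\bP),F^3(\bP))$ is a closed immersion of $X$ into the
variety of quadruples whose consecutive terms are in position $w$. As
$\ell(w^3)=3\ell(w)$, the latter is isomorphic to the variety of pairs in position
$w_Iw_0$. This is $\bG/\bL_I$, which is affine. Hence $X$ and $Y$ are affine.

It follows that $H^i_c(Y,k)=0$ for $i<28$ and $H^i(Y,k)=0$ for $i>28$. So it
suffices to show that
$\bb_\gamma R\Gamma_c(Y,k)e_s^L\to\bb_\gamma R\Gamma(Y,k)e_s^L$ is an isomorphism.

\emph{Step 2. Reduction to rank one local systems.} Each $N\in D^b(kL)$ defines a
complex $\cF_N$ of local systems on $X$, with
$R\Gamma_c(X,\cF_N)=R\Gamma_c(Y,k)\otimes^{\mathbb L}_{kL}N$, and likewise for
$R\Gamma$; see \cite[\S3]{BR03}. The $N$ for which
$\bb_\gamma R\Gamma_c(X,\cF_N)\to\bb_\gamma R\Gamma(X,\cF_N)$ is an isomorphism form
a thick subcategory $\mathcal N$. We have to show that $kLe_s^L\in\mathcal N$.

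For a sequence $\mathbf a=(a_1,\ldots,a_n)$ of simple reflections, let
$X(\mathbf a)$ be the Deligne--Lusztig variety and $\bar X(\mathbf a)$ its smooth
compactification. Its boundary is a divisor with normal crossings, with one term
for each letter, and its strata are the $X(\mathbf a')$ for the subsequences
$\mathbf a'$. We use a subscript $L$ for the varieties of $(\bL_I,\dot wF)$.

By the generation theorem \cite[\S\S8, 9]{BR03}, the module $kLe_1^L$ lies in the
thick subcategory generated by the complexes $R\Gamma_c(X_L(\mathbf v),k)$, with
$\mathbf v$ a sequence in $I$. Indeed, the unipotent summands of the complexes of
their covering varieties are iterated extensions of these. By induction on the
length of $\mathbf v$, the $R\Gamma(\bar X_L(\mathbf v),k)$ generate the same
subcategory. So it suffices to show that
\[
N_{\mathbf v}:=\hat s\otimes R\Gamma(\bar X_L(\mathbf v),k)\in\mathcal N.
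\]

Let $\mathbf x$ be a reduced expression of $x$, and put
$\bar Z:=\bar X(\mathbf v,\mathbf x,t)$. Let $\Delta_1,\ldots,\Delta_{28}$ be the
boundary divisors belonging to the letters of $(\mathbf x,t)$, and let
$j:Z\to\bar Z$ be the inclusion of their complement. By transitivity,
$Z\cong Y\times_L\bar X_L(\mathbf v)$, and the projection $\pi:Z\to X$ is proper.
Put $\cL:=\pi^*\cF_{\hat s}$. Then $\cF_{N_{\mathbf v}}\cong R\pi_*\cL$. So we have to
show that $\bb_\gamma$ annihilates the cone of
$R\Gamma_c(Z,\cL)\to R\Gamma(Z,\cL)$, which is $R\Gamma(\bar Z\setminus Z,Rj_*\cL)$.

\emph{Step 3. The boundary.} If $a_1\cdots a_nF(s)=s$, then $s$ defines a tame rank
one local system $\cL_s$ on $X(\mathbf a)$. By \cite[\S9]{DL76} and
\cite[\S7]{BR03}, it is ramified along the $i$th divisor if and only if the root
$a_1\cdots a_{i-1}(\alpha)$ is non-trivial on $s$, where $\alpha$ is the simple root
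of $a_i$. It extends across the other divisors, and on each stratum lying only on
these the extension restricts to the local system $\cL_s$ of that stratum.

On the open stratum of $Z$ we have $\cL=\cL_s$. For the letters of $\mathbf x$, the
roots in question are roots of $E_7$ with $\alpha_7$-coefficient $1$. So $\cL$ is
ramified along $\Delta_1,\ldots,\Delta_{27}$. Its local monodromy there is a
non-trivial character of order $3\neq p$, and hence $Rj_*\cL$ vanishes on these
divisors. For the letter $t$, the root is $vx(\alpha_8)$ with $v\in W_I$, which is
trivial on $s$. So $\cL$ extends across
$Z':=\Delta_{28}\setminus(\Delta_1\cup\cdots\cup\Delta_{27})$. On $Z'$, the complex
$Rj_*\cL$ has two non-zero cohomology sheaves, both isomorphic to the restriction of
this extension.

The strata of $Z'$ are the $X(\mathbf v',\mathbf x)$, for the subsequences
$\mathbf v'$ of $\mathbf v$. Thus every composition factor of the cohomology of our
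cone occurs in some $H_c^i(X(\mathbf v',\mathbf x),\cL_s)$. All letters of
$(\mathbf v',\mathbf x)$ lie in $I'$. So this module is Harish-Chandra induced from
the split Levi subgroup $L':=\bL_{I'}^F$, and the inducing module belongs to
$e_s^{L'}$ by \cite[\S9]{BR03}.

\emph{Step 4. Conclusion.} We have $C_{\bL_{I'}^*}(s)=\bE\bS'$, where $\bS'$ is a
maximal torus of $\bC$ containing the split torus $Z^\circ(\bL_{I'}^*)$. Hence
$R_{S'}^C(1)=1+\mathrm{St}$. The character $\sum\psi(1)\psi$, with $\psi$ running
over $\cE(L',s)$, is uniform, and its Harish-Chandra induction is a multiple of
$J(\xi\otimes(1+\mathrm{St}))$. So no $\chi_{\lambda,\gamma}$ occurs in any
$R_{L'}^G(\psi)$. As $\cE(L',s)$ is a basic set, $\bb_\gamma$ annihilates every
module Harish-Chandra induced from $kL'e_s^{L'}$. This completes the proof.
\end{proof}

\subsection{The general case}

\begin{prop}\label{E8Morita}
For every $\mu$, the algebra $\bb_\mu$ is Morita equivalent to a sum of unipotent
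blocks of a Levi subgroup of $G$ of type $E_7$, $E_6$ or $E_6A_1$.
\end{prop}

\begin{proof}
We choose an $F$-stable Levi subgroup $\bC_0$ of $\bC$. If $\mu=\gamma$, let
$\bC_0:=\bS$. If $\bC$ is split of type $A_2$ and $\mu(1)=q^2+q$, let $\bC_0$ be a
split Levi subgroup of type $A_1$. Otherwise let $\bC_0$ be a maximally split torus.
In all cases $\langle R_{C_0}^C(1),\mu\rangle=\pm1$. The group
$\bE\bC_0=C_{\bG^*}(Z^\circ(\bC_0))$ is a Levi subgroup of $\bG^*$; let $\bL$ be dual
to it. As $p\nmid|C_0|$, there is a sum $\bc$ of blocks of $kLe_s^L$ such that
$\cE(\bc)$ consists of the characters $\psi_\lambda:=\hat s\cdot(\lambda\otimes1)$.
Twisting by $\hat s^{-1}$ makes $\bc$ unipotent.

There is a $(\bb_\mu,\bc)$-bimodule $M$, lifting to $\cO$ and projective on both
sides, that affords $\pm\bb_\mu R_L^G$. If $\bC$ is split, then $\bL$ is split, and we
use Harish-Chandra induction. If $\bC$ is twisted and $\mu\neq\gamma$, we compose
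the Bonnaf\'e--Rouquier equivalence for $L\leq L'$ with Harish-Chandra induction from
$L'$, in the notation of Step~4 above. If $\mu=\gamma$, Proposition~\ref{Middle}
shows that $\bb_\gamma R\Gamma_c(Y,\cO)e_s^L$, which is perfect on both sides, is a
bimodule of this kind placed in degree $28$.

Let $a_{\lambda'\lambda}\geq0$ be the multiplicity of $\chi_{\lambda',\mu}$ in
$M\otimes\psi_\lambda$, and put $a:=(a_{\lambda'\lambda})$. If $\phi$ is a uniform
unipotent class function on $E$, transitivity gives
\[
R_L^G(\hat s\cdot(\phi\otimes1))=\pm J(\phi\otimes R_{C_0}^C(1)).
\]
Regard $\xi$ as the positive vector $(\lambda(1))_\lambda$. Taking $\phi=\xi$, we get
$a\xi=\xi$. Next, $J(\xi\otimes\mu)$ is uniform, and Lusztig induction commutes with
uniform projection. Taking for $\phi$ the uniform projection of $\lambda$, we
therefore get $a^{\mathsf T}\xi=\xi$. So $aa^{\mathsf T}\xi=\xi$. The entries of
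$aa^{\mathsf T}$ are non-negative integers, and its diagonal entries are positive.
Hence $aa^{\mathsf T}=1$, and $a$ is a permutation matrix.

Thus the exact biadjoint functors given by $M$ and its dual induce mutually inverse
bijections between the basic sets $\cE(\bc)$ and $\cE(\bb_\mu)$. So they induce
mutually inverse maps on the Grothendieck groups over $k$, and they send simple
modules to simple modules. The units and counits are non-zero on simple modules,
hence isomorphisms there. By exactness they are isomorphisms on all modules.
\end{proof}

\section{The Brauer trees of finite groups}

\subsection{Realizing trees}

Let $F_r$ be the Frobenius morphism of a split $\FF_r$-structure on the connected
reductive group $\bG$, with split maximal torus $\bT$. Suppose that $F$ commutes
with $F_r$ and stabilizes $\bT$, that $p$ is good, and that
$p\nmid|Z(\bG)/Z^\circ(\bG)|$.

\begin{lem}\label{Field}
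Let $\bb$ be a unipotent block of $G$ with defect group $D$, and put
$\Gamma:=G\rtimes\langle F_r\rangle$. Then $\Gamma$ fixes the simple $\bb$-modules,
and $\cI_\Gamma(\bb)=\cI_G(\bb)\langle r\rangle$. If $f$ divides the order of
$r^{e(\bb)}$ modulo $p$, then $\wedge^f\tau(\bb)$ occurs.
\end{lem}

\begin{proof}
Field automorphisms fix unipotent characters \cite[Theorem~4.5.11]{GM}, and
$\cE(\bb)$ is a basic set. This gives the first claim.

The group $D$ lies in an $F$-stable torus ${}^g\bT$, where we may assume that
$\dot w:=g^{-1}F(g)\in N_\bG(\bT)$ is fixed by $F_r$. Then $gF_r(g)^{-1}\in G$.
Conjugation by $g$ therefore replaces $F$ by $\dot wF$, moves $D$ into $\bT$, and
turns an element of the coset $GF_r$ into $F_r$. Now $F_r$ raises the elements of
$D$ to the $r$th power. It stabilizes $C^\circ_\bG(D)$ and acts trivially on its root
system, so it fixes the unipotent characters of $C_\bG^\circ(D)^{\dot wF}$. By
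\cite[Th\'eor\`eme~3.2]{BM89}, the block $\bb_D$ covers a unipotent block of this
normal subgroup of $p$-power index. Hence $F_r$ fixes $\bb_D$, and the second claim
follows.

The order of $r^{e(\bb)}$ is that of $\cI_\Gamma(\bb)/\cI_G(\bb)$. Choose a
$p'$-subgroup of $\langle F_r\rangle$ mapping onto the subgroup of order $f$ of this
quotient, and apply Lemma~\ref{Inertial}(b).
\end{proof}

Let $\mathsf X$ be one of $G_2$, $F_4$, $E_6$, ${}^2E_6$, $E_7$, $E_8$, and let
$d\geq3$. Consider a unipotent $d$-cuspidal pair $(\bM,\lambda)$ in type
$\mathsf X$ such that $\Phi_d$ divides the order polynomial of $Z^\circ(\bM)$
exactly once. If $p\geq7$ and $q$ has order $d$ modulo $p$, this pair defines a
block of $\mathsf X(q)$ with cyclic defect group of order $\Phi_d(q)_p$; see
\cite{CE94}. Its planar tree and the position of the non-unipotent vertex are
known, and they do not depend on $p$ and $q$; see \cite{CDR} and the references
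given there. We call these finitely many trees the \emph{generic trees of level
$d$}. The other cyclic unipotent blocks of $\mathsf X(q)$ have $d\leq2$ and at most
two simple modules.

\begin{prop}\label{Existence}
Every linear Brauer tree for $D$ occurs. If $p\geq7$ and $d\mid p-1$, so does every
unfolding of a generic tree of level $d$.
\end{prop}

\begin{proof}
Choose an odd prime $r$ which is a primitive root modulo $p^2$. For $d\mid p-1$ put
$q:=r^{p^{l-1}(p-1)/d}$. Then $q$ has order $d$ modulo $p$, and
$\Phi_d(q)_p=p^l$. By Lemma~\ref{Field}, all unfoldings of the trees of unipotent
blocks over $\FF_q$ with defect group $D$ occur. This proves the second claim.

For the first, it suffices to find among these trees the line whose exceptional
vertex has branches of lengths $a>b\geq0$, whenever $e:=a+b$ divides $p-1$. (A line
with $a=b$ is an unfolding of one with $b=0$.) If $e=1$, the unfoldings are
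afforded by the groups $D\rtimes C_f$. For $e>1$ we use the description of the
unipotent blocks of weight one in \cite[\S\S5, 6]{FS90}. Their trees are lines.

Let $e$ be odd, and take $d=2e$. For the block of $\mathrm{GU}_n(q)$ with a given
$e$-core, the lengths of the branches are the numbers of even and of odd
$\beta$-numbers of the core that can be increased by $e$. These $\beta$-numbers are
the last beads on the $e$ runners of the abacus. As $e$ is odd, their parities can
be prescribed freely.

Let $e$ be even, and take $d=e$. For a block of type $B_n$, $D_n$ or ${}^2D_n$ with
a non-degenerate $(e/2)$-cocore, the lengths of the branches are the numbers of
entries in the first, respectively second, row of the cocore at which an
$(e/2)$-cohook can be added. The abacus for cohooks has $e$ runners, and on each of
them the positions alternate between the two rows. So we may let $a$ runners end in
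the first row and $b$ in the second. The resulting symbol has defect
$(a-b)/2\neq0$. It is thus non-degenerate, and it is the cocore of a block of weight
one in one of these types.
\end{proof}

\subsection{A reduction lemma}

\begin{lem}\label{Reduction}
If a Brauer tree for $D$ occurs and is not linear, then it is the tree of a block
$\bB$ of a group $\Gamma$ with a quasisimple normal subgroup $S\geq D$, such that
$C_\Gamma(S)=Z(\Gamma)$ is a $p'$-group.
\end{lem}

\begin{proof}
Choose $(\Gamma,\bB)$ with the given tree and with
$[\Gamma:O_{p'}(Z(\Gamma))]$ minimal. By the Fong--Reynolds theorem, every block of a
normal subgroup covered by $\bB$ is stable. We have $O_p(\Gamma)=1$, as otherwise
$D_1\unlhd\Gamma$ and the tree is an unfolding of a single edge.

Suppose that $\bB$ covers a nilpotent block of $N\unlhd\Gamma$, where
$N\geq Z(\Gamma)$. By \cite{KP90}, $\bB$ is Morita equivalent to a block of a central
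$p'$-extension of a group of order $|D\cap N|\,[\Gamma:N]$. Minimality gives
$N=(D\cap N)\times Z(\Gamma)$, and so $N=Z(\Gamma)$.

Hence the Fitting subgroup of $\Gamma$ is central, and the blocks of the components
covered by $\bB$ have non-trivial defect groups. The direct product of these defect
groups is cyclic. So $\Gamma$ has exactly one component $S$, and
$C_\Gamma(S)=Z(\Gamma)$. The block $\bb$ of $S$ covered by $\bB$ is not nilpotent.

Suppose that $D\not\leq S$. The block of $SD$ covering $\bb$ has defect group $D$.
Its inertial quotient centralizes $D/(D\cap S)\neq1$, so is trivial. This block
therefore has only one simple module, and $D$ is transitive on the simple
$\bb$-modules. As $e(\bb)\mid p-1$, we get $e(\bb)=1$, a contradiction.
\end{proof}

\subsection{The classification}

\begin{thm}\label{MainTrees}
Let $p\geq7$. A Brauer tree $\tau$ for $D$ occurs if and only if one of the
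following holds.

{\rm(a)} It is an unfolding of a line.

{\rm(b)} It is an unfolding of a generic tree of level $d$, where $d\mid p-1$.

{\rm(c)} We have $\tau=\wedge^f\tau_0$, where $\tau_0$ is the tree of a unipotent
block with defect group $D$ of a Suzuki or Ree group in characteristic $r$, and $f$
divides the order of $r^{e(\tau_0)}$ modulo $p$.

{\rm(d)} It is the tree of a block of a group $\Gamma$ such that
$p\nmid|Z(\Gamma)|$ and $\Gamma/Z(\Gamma)$ is almost simple, with socle a sporadic
group, the Tits group, or a group with exceptional Schur multiplier.

Case {\rm(d)} comprises finitely many trees, and none if $p>71$.
\end{thm}

\begin{proof}
The last assertion is clear from the orders of the groups in (d). All listed trees
occur, by Proposition~\ref{Existence} and Lemma~\ref{Field}.

Conversely, suppose that $\tau$ occurs and satisfies neither (a) nor (d). Take
$\Gamma$, $S$ and $\bB$ as in Lemma~\ref{Reduction}, and let $\bb$ be the block of
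$S$ covered by $\bB$. By Lemma~\ref{Normal},
\[
\tau=\wedge^f(\tau(\bb)/A),
\]
where $A$ is induced by $\Gamma$, and $\tau(\bb)$ is not linear.

Every element of $A_n$ is real in $S_n$, and every element of $2.A_n$ is real in
$2.S_n$. Indeed, a class of even permutations splits in $2.S_n$ only if its elements
have odd order, and then the two classes are distinguished by their element orders.
So Lemma~\ref{Reality} excludes these groups. In defining characteristic, only
$\mathrm{SL}_2(p)$ and $\mathrm{PSL}_2(p)$ have cyclic blocks. They are excluded
likewise, as the elements of $\mathrm{SL}_2(p)$ are real in $\mathrm{GL}_2(p)$.

Hence $S$ is a central quotient of $G=\bG^F$, with $\bG$ simple and simply connected
in characteristic $r\neq p$. Let $s\in G^*$ be a semisimple $p'$-element such that
the characters of $\bb$ lie in the series $\cE(G,sy)$, for $p$-elements $y$
commuting with $s$. If all simple factors of $C^\circ_{\bG^*}(s)$ are classical, the
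same holds for each $C^\circ_{\bG^*}(sy)$, and Lemma~\ref{Plain} makes $\tau(\bb)$
linear. So $C^\circ_{\bG^*}(s)$ has a non-classical factor. Then $Z(G)$ is a
$p'$-group, and we regard $\bb$ as a block of $G$. By inspection of the root
systems, three cases remain.

\emph{Case 1: $s=1$.} By Lemma~\ref{Reality}, $\cE(\bb)$ contains a non-real
character. Such a unipotent character is fixed by all automorphisms
\cite[Theorem~4.5.11]{GM}, so $A=1$ by \eqref{Free}. If $G$ is not a Suzuki or Ree
group, $\tau(\bb)$ is generic and (b) holds. Otherwise
$\Aut(G)=G\rtimes\langle F_r\rangle$, and (c) follows from Lemmas~\ref{Inertial}(a)
and \ref{Field}.

\emph{Case 2: $G$ is of type ${}^2F_4$, and $C_{\bG^*}(s)$ is a Levi subgroup of type
${}^2B_2$.} By the Bonnaf\'e--Rouquier theorem and Lemma~\ref{Factor}, $\tau(\bb)$ is
the tree of a unipotent block of a Suzuki group $G_0$. This is the principal block,
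the only unipotent block of positive defect. So $\cE(\bb)$ has a unique character of
least degree, and $A=1$ by \eqref{Free}.

As $G$ contains $G_0\times G_0$, its Sylow $p$-subgroups are non-cyclic; they are
abelian, because $p\geq7$. Since $D=O_p(C_G(D))$, the Levi subgroup $C_\bG(D)$ is not
a torus. Being $F$-stable, it is of type $B_2$ or $A_1\tilde A_1$, and its relative
Weyl group is a $2$-group. So $N_G(D)$ acts on $D$ as a $2$-group. The morphism
$F_2$ maps each semisimple element of $G$ to a conjugate of its square. Hence the odd
part of $\cI_\Gamma(\bb)$ lies in $\langle2\rangle$. Also $\cI_\Gamma(\bb)/\cI_S(\bb)$
has odd order, because $\mathrm{Out}(S)$ has. Thus
$\cI_\Gamma(\bb)\leq\cI_S(\bb)\langle2\rangle$, and (c) holds by
Lemma~\ref{Inertial}(a).

\emph{Case 3: $\bG$ is of type $E_7$ or $E_8$, $s\neq1$, and $C^\circ_{\bG^*}(s)$ has
a factor $\bE$ of type $E_6$ or $E_7$.} Choose a regular embedding with
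$p\nmid[\tilde G:G]$. For $E_8$ take $\tilde\bG=\bG$; for $E_7$ take a
one-dimensional centre with $q-1$ or $q+1$ rational points. Let $\tilde\bb$ be a
block of $\tilde G$ covering $\bb$, in the series of a lift $\tilde s$ of $s$. By
Lemma~\ref{Normal}, $\tau(\tilde\bb)$ is an unfolding of $\tau(\bb)/A_0$, where $A_0$
is induced by the stabilizer of $\bb$ in $\tilde G$. In particular, it is not linear.

Either the centralizer of $\tilde s$ is a Levi subgroup, or we are in the situation
of Section~4. By the Bonnaf\'e--Rouquier theorem, respectively by
Lemma~\ref{E8Blocks} and Proposition~\ref{E8Morita}, the block $\tilde\bb$ is Morita
equivalent to a unipotent block of a Levi subgroup of type $E_7$, $E_6$ or $E_6A_1$.
By Lemma~\ref{Factor}, $\tau(\tilde\bb)$ is a generic tree, of level dividing $p-1$.

Label a character of $\cE(\tilde\bb)$ by the $E$-component of its Jordan
correspondent. By Lemmas~\ref{Factor} and \ref{E8Blocks}(b), these labels are
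distinct. Label a character of $\cE(\bb)$ likewise, using any character of $\tilde G$
above it. All automorphisms of $E$ fix its unipotent characters. So the properties
of $J$ recalled in Subsection~\ref{Reductive} show that the labels are well defined
and preserved by $A$.

Every character of $\cE(\bb)$ lies under one of $\cE(\tilde\bb)$, and conversely.
Hence exactly $e(\tilde\bb)$ labels occur on $\cE(\bb)$, and by Clifford theory the
characters with a given label form one $A_0$-orbit. By \eqref{Free}, it follows that
$A\leq A_0$ and $e(\bb)/|A_0|=e(\tilde\bb)$. Thus $\tau(\tilde\bb)=\tau(\bb)/A_0$,
and $\tau$ is an unfolding of this tree. So (b) holds.
\end{proof}

\begin{cor}\label{Classification}
Let $p>71$. The Morita equivalence classes of $p$-blocks with defect group $D$
correspond bijectively to the isomorphism classes of Brauer trees $\tau$ for $D$
satisfying {\rm(a)}, {\rm(b)} or {\rm(c)} of {\rm Theorem~\ref{MainTrees}}. The source
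algebra equivalence classes correspond bijectively to the triples consisting of such
a tree, either of its two type functions, and any of the $2^{l-1}$ indecomposable
capped endo-permutation $kD$-modules on which $D_1$ acts trivially.

The same holds for $p=3$, where every Brauer tree is a line.
\end{cor}

\begin{proof}
Combine Theorem~\ref{MainSigns} with Theorem~\ref{MainTrees}, or with
Proposition~\ref{Existence} if $p=3$.
\end{proof}

\end{document}
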